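# The unitary nilpotent part of the surgery obstruction groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a group $G$, the Farrell–Jones conjecture identifies the part of $L_*(\mathbb ZG)$ that is not assembled from finite subgroups with a graded group $\mathcal U_*(G)$, built out of Cappell's UNil groups. We prove, for every $G$, that $8\,\mathcal U_*(G)=0$, and that $\mathcal U_*(G)$ vanishes if and only if no element of infinite order is inverted by an element of finite order. Otherwise $\mathcal U_3(G)$ has exponent 4 or 8, and both occur. For Farrell–Jones groups this gives a necessary and sufficient condition for the vanishing of Cappell's splitting obstruction groups. The tools are 2-adic completion and the affine group of the rational line.

## 1. Introduction and statement of results

The purpose of this paper is to decide, for an arbitrary group, when unitary nilpotent terms are present in its surgery obstruction groups, and how large their exponent can be. We begin with the history. The main results are Theorems 1.1, 1.2 and 1.5.

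Let $Y$ be a two-sided, $\pi_1$-injective hypersurface in a closed $n$-manifold $X$. Can a homotopy equivalence $M\to X$ be split along $Y$? Cappell [C1, C2] found an obstruction in a group $\mathrm{UNil}_{n+1}$, which depends only on the action of $\pi_1X$ on the dual tree. He proved that this group vanishes when $\pi_1Y$ is square root closed. That condition is sufficient but not necessary. Farrell [Fa] proved that the exponent of UNil divides four.

The first case not covered by Cappell's vanishing theorem is the infinite dihedral group $D_\infty$. Building on [CR], Connolly and Davis [CD] computed its UNil groups and showed that $\mathrm{UNil}_3$ has infinitely many independent elements of order four. Banagl and Ranicki [BR] computed $\mathrm{UNil}_3$ independently. Khan [Kh] studied $K\times D_\infty$ for certain finite groups $K$.

The passage to general groups is governed by the conjecture of Farrell and Jones [FJ]. Throughout, $L_n$ denotes quadratic $L$-theory with decoration $\langle-\infty\rangle$ and trivial orientation character, and $\mathbb Z_m$ is cyclic of order $m$. Let $E_{fin}G$ and $E_{vc}G$ be the classifying spaces for the families of finite and of virtually cyclic subgroups. Set
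$$\mathcal U_n(G)=H^G_n(E_{vc}G,E_{fin}G;\mathbf L).$$
We call $G$ a *Farrell–Jones group* if $H^H_*(E_{vc}H;\mathbf L)\to L_*(\mathbb ZH)$ is an isomorphism for all $H\subseteq G$. Examples are hyperbolic and CAT(0) groups [BL], $GL_n(\mathbb Z)$ [BLRR], and solvable groups [We]. For such groups $\mathcal U_*(G)$ is the relative term of the assembly map
$$H^G_*(E_{fin}G;\mathbf L)\to L_*(\mathbb ZG).\tag{1}$$

When the maximal virtually cyclic subgroups of $G$ are suitably isolated, $\mathcal U_*(G)$ is the direct sum of their contributions; see [CDK, LR]. In general these contributions are glued together by a homotopy colimit. A class might then be killed, and extensions might raise the exponent without bound. We show that the Connolly–Davis classes of order four always survive, and that the exponent can rise, but only once.

Call $h\in G$ *reflected* if it has infinite order and $ghg^{-1}=h^{-1}$ for some $g$ of finite order. Let $Q(h)\subseteq\mathbb Q^\times$ be the subgroup generated by $-1$, $2$, and the ratios $m/n$ for which $h^m$ is conjugate to $h^n$.

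**Theorem 1.1.** *Let $G$ be any group.*

1. *$8\,\mathcal U_n(G)=0$ for all $n$.*
2. *If $G$ has no reflected element, then $\mathcal U_*(G)=0$.*
3. *If $G$ has a reflected element $h$, then $\mathcal U_3(G)$ has an element of order four. If $Q(h)$ has infinite index in $\mathbb Q^\times$, then $\mathcal U_3(G)$ contains $(\mathbb Z_4)^\infty$.*
4. *Suppose $G$ contains elements $a,s,\tau$, with $\tau$ of infinite order and*
$$a^2=1,\qquad a\tau a=\tau^{-1},\qquad as=sa,\qquad s\tau s^{-1}=\tau^2 .$$
*Then $\mathcal U_3(G)$ has an element of order eight.*

Part (2) is due to Lück [Lü] and is included for completeness. Part (4) shows that Farrell's bound does not extend to $\mathcal U_*(G)$, and that (1) is sharp.

If $G$ acts on a tree $T$ without inversions, write
$$\mathrm{UNil}_n(G,T)=H_n^G(\mathrm{pt},T;\mathbf L).$$
This is the obstruction to the Mayer–Vietoris sequence. For an amalgamated product or an HNN extension it is Cappell's group with decoration $\langle-\infty\rangle$. The next theorem is the exact form of his vanishing theorem.

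**Theorem 1.2.** *Let a Farrell–Jones group $G$ act on a tree $T$ without inversions. If every reflected element fixes a point of $T$, then $\mathrm{UNil}_*(G,T)=0$. Otherwise $\mathrm{UNil}_3(G,T)$ contains $(\mathbb Z_4)^\infty$.*

So these graded groups are either zero or infinitely generated, and in the second case elements of order four are always present.

**Corollary 1.3.** *Let $X$ be a closed oriented manifold of dimension $4k+2\ge6$ whose fundamental group is a Farrell–Jones group. Let $Y\subset X$ be a connected, two-sided, $\pi_1$-injective hypersurface. Suppose some reflected element has no fixed point in the dual tree. Then infinitely many $h$-cobordism classes of homotopy equivalences $M\to X$ do not split along $Y$.*

**Corollary 1.4.** *For a Farrell–Jones group $G$, the map (1) is an isomorphism in all degrees if and only if $G$ has no reflected element. If $G$ is hyperbolic or CAT(0), this is equivalent to the finite generation of $L_3(\mathbb ZG)$.*

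For example, $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ is inverted by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Hence $L_3(\mathbb Z[SL_n(\mathbb Z)])$ is infinitely generated for all $n\geq2$, although $SL_2(\mathbb Z)$ contains no copy of $D_\infty$.

The lower bounds all come from one calculation.

**Theorem 1.5.** *Let $A\subseteq\mathbb Q$ be a subring, and let $Q\subseteq A^\times$ be a subgroup containing $-1$ and $2$. Put $X=(A\smallsetminus0)/Q$. Then*
$$L_n(\mathbb Z[A\rtimes Q])\cong L_n(\mathbb ZQ)\oplus\mathcal U_n(A\rtimes Q),$$
*and*
$$\mathcal U_n(A\rtimes Q)\cong\mathbb Z_2[X],\quad 0,\quad\mathbb Z_2[X],\quad\mathbb Z_8[X]\qquad\text{for } n\equiv0,1,2,3\pmod4 .$$

For $\mathbb Q\rtimes\mathbb Q^\times$ the groups are $\mathbb Z_2,0,\mathbb Z_2,\mathbb Z_8$. They are finite, so the index hypothesis in Theorem 1.1(3) cannot be dropped. They are also isomorphic to the hyperquadratic groups $\widehat L^{n+1}(\mathbb Z)$. This group of affine maps turns out to be universal: for *every* $G$ there is a homomorphism
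$$\mathcal U_*(G)\to\mathcal U_*(\mathbb Q\rtimes\mathbb Q^\times),$$
even though there need be no homomorphism of groups to induce it.

We do not compute $\mathcal U_*(G)$ for general $G$, and our lower bounds are proved only for the trivial orientation character. Theorem 1.1 is unconditional. The statements about $L_*(\mathbb ZG)$ itself need the Farrell–Jones hypothesis.

The Verschiebung module structure found in [CD] is the essential input to Theorem 1.5. Comparison with the 2-adic completion is a classical device in $L$-theory [R2]. Sorting virtually cyclic subgroups by commensurability goes back to Lück and Weiermann [LW].

## 2. Definitions

Let $\mathbf{Gr}$ be the 2-category of groups, homomorphisms and conjugations. The $L$-spectrum of the integral group ring is a functor $\mathbf L$ on $\mathbf{Gr}$, and it defines equivariant homology spectra $H^G(-;\mathbf L)$ [DL]. All colimits of spectra below are homotopy colimits. Write
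$$\mathbf U(G)=H^G(E_{vc}G,E_{fin}G;\mathbf L).$$

For $V$ virtually cyclic, $\mathbf U(V)$ is the cofiber of $\operatorname{colim}\mathbf L(K)\to\mathbf L(V)$, the colimit being over injections $K\to V$ of finite groups. These are cofinal among all homomorphisms from finite groups, since every homomorphism factors through its image. Hence $\mathbf U(V)$ is functorial for *all* homomorphisms of virtually cyclic groups.

A virtually cyclic group $V$ has a largest finite normal subgroup $K_V$, and $\overline V=V/K_V$ is trivial, infinite cyclic, or infinite dihedral. In the last case $V$ has *dihedral type*.

A group of dihedral type is generated by finite subgroups. It has an infinite cyclic normal subgroup, whose generator is reflected. Conversely, if $g$ has finite order and inverts an element $h$ of infinite order, then $\langle g,h\rangle$ has dihedral type.

Let $\mathcal D(G)$ be the full subcategory of the orbit category on the orbits $G/V$ with $V$ of dihedral type.

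**Lemma 2.1.** $\mathbf U(G)\simeq\operatorname{colim}_{G/V\in\mathcal D(G)}\mathbf U(V)$.

*Proof.* For any $G$-CW pair $Z$ we have
$$H^G(E_{vc}G\times Z;\mathbf L)\simeq\operatorname*{colim}_{G/V}H^V(Z;\mathbf L),\tag{2}$$
where $V$ runs over all virtually cyclic subgroups. Take $Z=(\mathrm{pt},E_{fin}G)$. By [Lü, Lemma 4.2], $\mathbf U(V)=0$ unless $V$ has dihedral type. A virtually cyclic group containing a group of dihedral type is again of dihedral type. So the functor $\mathbf U$ is the left Kan extension of its restriction to $\mathcal D(G)$, and the two colimits agree. ∎

This proves Theorem 1.1(2). It also shows that $\mathcal U_*$ commutes with directed unions.

**Lemma 2.2.** *If $G=N\rtimes\langle s\rangle$ with $s$ of infinite order, there is a natural exact sequence*
$$\cdots\to\mathcal U_n(N)\xrightarrow{1-s_*}\mathcal U_n(N)\to\mathcal U_n(G)\to\mathcal U_{n-1}(N)\to\cdots .$$

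*Proof.* Let $G$ act on $\mathbb R$ through $G/N$. The spectrum $H^G((E_{vc}G,E_{fin}G)\times\mathbb R;\mathbf L)$ is the mapping torus of $s_*$ on $\mathbf U(N)$. By (2), its map to $\mathbf U(G)$ is an equivalence if this holds for each virtually cyclic $V$. If $V$ has dihedral type, it lies in $N$ and acts trivially on $\mathbb R$. Otherwise both sides vanish. ∎

We now recall the computation for $D_\infty$. Give $\mathbb Z[t]$ the trivial involution. Let $NL_n$ be the kernel of the map $L_n(\mathbb Z[t])\to L_n(\mathbb Z)$ given by $t\mapsto0$. The ring maps $V_k\colon t\mapsto t^k$ make $NL_n$ a module over $\mathcal V=\mathbb Z[V_2,V_3,V_5,\dots]$.

**Theorem 2.3** (Connolly–Davis [CD]). *$NL_0=NL_1=0$, and*
$$NL_2\cong\mathcal V/\langle2,V_2-1\rangle,\qquad NL_3\cong\mathcal V/\langle4,2V_2-2\rangle\ \oplus\ \bigoplus_{i=0}^\infty\mathcal V/\langle2,V_2\rangle .$$
*The first summand of $NL_3$ is generated by the boundary of the quadratic linking form $\mathcal N_{t,1}$. Here $\mathcal N_{c,1}$ is the form on $\mathbb Z_2[t]^2$ presented by the matrix $\frac12\left(\begin{smallmatrix}c&1\\1&2\end{smallmatrix}\right)$.*

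Regard $\mathbb Q\rtimes\mathbb Q^\times$ as the group of affine maps of $\mathbb Q$. Let $a$ be the map $y\mapsto-y$, and let $\tau_x$ be translation by $x>0$. Put $D_x=\langle a,\tau_x\rangle\cong D_\infty$.

Since $\tau_x^{-1}a=a\tau_x$, there is a duality-preserving functor $\Phi_x$ from free $\mathbb Z[t]$-modules to free $\mathbb ZD_x$-modules. It sends the matrix $M(t)$ of a homomorphism to $M(\tau_x)$, and the matrix $\psi(t)$ of a form to $a\psi(\tau_x)$; compare [BDK]. Clearly
$$\Phi_x\circ V_k=\Phi_{kx}.\tag{3}$$

**Proposition 2.4.** *$\Phi_x$ induces an isomorphism $NL_n\to\mathcal U_n(D_x)$.*

*Proof.* The line is a model for $E_{fin}D_x$, and the Whitehead and lower $K$-groups involved vanish. So Cappell's inclusion identifies $\mathrm{UNil}_n(\mathbb Z;\mathbb Z,\mathbb Z)$ with $\mathcal U_n(D_x)$ [C1, CDK].

Connolly and Ranicki [CR] give an isomorphism $r\colon\mathrm{UNil}_n(R;R,R)\to NL_n(R)$, natural in the ring $R$. In even degrees it sends a pair of forms $(\psi_1,\psi_2)$ on dual modules to $\left(\begin{smallmatrix}t\psi_1&1\\0&\psi_2\end{smallmatrix}\right)$. Apply $\Phi_x$, and multiply the second block of basis vectors by $a$. The result is $\left(\begin{smallmatrix}b\psi_1&1\\0&a\psi_2\end{smallmatrix}\right)$ with $b=a\tau_x$, which is Cappell's form.

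Thus $\Phi_x\circ r$ is Cappell's inclusion in even degrees, for every $R$. The odd degrees follow by taking $R=\mathbb Z[z,z^{-1}]$ and using the Shaneson–Ranicki splitting. ∎

## 3. The proof of Theorem 1.1(1)

We use the extension of $L^{\langle-\infty\rangle}$ to Poincaré $\infty$-categories. By the main theorem of [CDH], it takes Poincaré–Karoubi sequences to fiber sequences and is lax symmetric monoidal.

For a group $\Gamma$, let $\mathcal T(\Gamma)$ be the category of perfect $\mathbb Z\Gamma$-complexes that become acyclic on inverting 2. Give it the quadratic structure of the usual duality. There is a fiber sequence, functorial in $\Gamma$,
$$\mathbf L(\mathcal T(\Gamma))\to\mathbf L(\mathbb Z\Gamma)\to\mathbf L(\mathbb Z[\tfrac12]\Gamma).$$

The analogue of $\mathbf U(G)$ for the third functor is zero. Indeed, Lemma 2.1 holds with any coefficient ring, and Cappell's groups vanish over $\mathbb Z[\frac12]$ [C1]. Therefore
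$$\mathbf U(G)\simeq H^G(E_{vc}G,E_{fin}G;\mathbf L\circ\mathcal T).$$

Let $\widehat{\mathbb Z}_2$ be the ring of 2-adic integers. Extension of scalars identifies $\mathcal T(\Gamma)$, together with its duality, with the corresponding category of $\widehat{\mathbb Z}_2\Gamma$-complexes. This is because both categories are generated by the cone of multiplication by 2, whose endomorphism complex is unchanged by completion.

So $\mathbf L\circ\mathcal T$ takes values in modules over the symmetric $L$-spectrum of $\widehat{\mathbb Z}_2$. Consequently $\mathcal U_*(G)$ is a module over the ring $L^0(\widehat{\mathbb Z}_2)$.

Now $-7$ is a square in $\widehat{\mathbb Z}_2$, so $-1=-7+4+1+1$ is the norm of a quaternion over $\widehat{\mathbb Z}_2$. Multiplication by that quaternion is an isometry $4\langle-1\rangle\cong4\langle1\rangle$. Hence $8=0$ in $L^0(\widehat{\mathbb Z}_2)$. ∎

The same proof applies with any orientation character.

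## 4. Lifting and halving the element of order four

We represent elements of $L_3$ by skew-quadratic formations. The rules we use are listed in the Appendix.

Let $H$ be the hyperbolic plane over $\mathbb Z[t]$. It has a basis $E,F$ with $\lambda(E,F)=1$ and $\mu(E)=\mu(F)=0$, where $\mu$ takes values in $\mathbb Z_2[t]$. For $c\in t\mathbb Z[t]$ put
$$\beta(c)=\big[H;\ \langle E\rangle,\ \langle(1-2c)E+2cF\rangle\big]\in NL_3 .$$

Let $P(t)$ be the skew-quadratic form with matrix $\left(\begin{smallmatrix}t&1\\0&1\end{smallmatrix}\right)$. It has a basis $e,f$ with $\lambda(e,f)=1$, $\mu(e)=t$ and $\mu(f)=1$. Define
$$T^c(e)=e+cf,\qquad T^c(f)=f .$$
Then $\mu(T^ce)=t+c+c^2$. So $T^{2c}$ is an automorphism of $P(t)$, and $T^{t}$ and $T^{-t}$ are isometries $P(t^2)\to P(t)$.

**Lemma 4.1.** *$[T^{2c}]=\beta(c)$; in particular $\beta$ is additive. The boundary of $\mathcal N_{c,1}$ is $\pm\beta(c)$.*

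*Proof.* In $P\oplus-P$, both the diagonal and the graph of $T^{2c}$ contain $\ell=(f,f)$. Apply Lemma A.1. The module $\ell^\perp/\ell$ has the basis $E=(e,e)$, $F_0=(f,0)$, with $\lambda(E,F_0)=1$, $\mu(E)=0$ and $\mu(F_0)=1$. The two Lagrangians become $\langle E\rangle$ and $\langle E+2cF_0\rangle$. Putting $F=F_0+E$ gives a hyperbolic basis, and $E+2cF_0=(1-2c)E+2cF$.

Up to a sign convention, the boundary of $\mathcal N_{c,1}$ is the formation on $H\oplus H$ with Lagrangians $\langle E_1,E_2\rangle$ and $\langle g_1,g_2\rangle$, where
$$g_1=cE_1+E_2+2F_1,\qquad g_2=E_1+2E_2+2F_2$$
(see [R2, §3.5]). Replacing the first Lagrangian by $\langle F_1,E_2\rangle$ does not change the class.

Since $\lambda(F_1,g_2)=-1$, Lemma A.1 applies with $\ell=F_1$. The second Lagrangian meets $F_1^\perp$ in $\langle g_1-cg_2\rangle$. So we obtain
$$\big[H;\ \langle E_2\rangle,\ \langle(1-2c)E_2-2cF_2\rangle\big].$$
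The anti-isometry $F_2\mapsto-F_2$ shows that this is $-\beta(c)$. ∎

Thus $\beta(t)$ generates the summand $\mathcal V/\langle4,2V_2-2\rangle$ in Theorem 2.3, and $V_k\beta(t)=\beta(t^k)$.

The next proposition is what allows us to treat groups that contain no copy of $D_\infty$.

**Proposition 4.2.** *Let $V\to D_x$ be a surjection with finite kernel $K$. For every $k\geq1$, the class $\Phi_x\beta(t^k)$ is in the image of $L_3^p(\mathbb ZV)$.*

*Proof.* Let $m=|K|$. Let $\Sigma\in\mathbb ZV$ be the sum of the elements of $K$; it is central and self-conjugate. The square of rings with involution
$$\begin{array}{ccc}\mathbb ZV&\to&\mathbb ZD_x\\\downarrow&&\downarrow\\\mathbb ZV/(\Sigma)&\to&\mathbb Z_m[D_x]\end{array}$$
is cartesian, and all its maps are onto. By the Mayer–Vietoris sequence in quadratic $L$-theory [R2, §6.3], an element of $L_3^h(\mathbb ZD_x)$ that vanishes in $L_3^h(\mathbb Z_m[D_x])$ lifts to $L^p_3(\mathbb ZV)$.

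Let $m'$ be the odd part of $m$, and put $c=m't^k$. Then $2c$ is nilpotent modulo $m$, so $1-2c$ is a unit of $\mathbb Z_m[t]$. Modulo $m$, both Lagrangians of $\beta(c)$ are therefore complementary to $\langle F\rangle$, and the class vanishes.

So $\Phi_x\beta(c)$ lifts. Finally $\beta(c)=m'\beta(t^k)=\pm\beta(t^k)$, because $\beta(t^k)$ has order four. ∎

Let $s$ be the affine map $y\mapsto2y$, and put $\tau=\tau_1$. Let
$$G_0=\langle a,s,\tau\rangle=\mathbb Z[\tfrac12]\rtimes\langle-1,2\rangle .$$

**Proposition 4.3.** *There is an element $\phi\in L_3^h(\mathbb ZG_0)$ with $2\phi=\Phi_1\beta(t)$.*

*Proof.* We have $sa=as$ and $s^{-1}\tau^2s=\tau$. So over $\mathbb ZG_0$ the scalar matrix $s$ is an isometry $\Phi_1P(t)\to\Phi_1P(t^2)$. Hence
$$\alpha_\pm=\Phi_1(T^{\pm t})\cdot s$$
are automorphisms of $\Phi_1P(t)$. They satisfy $\alpha_+=\Phi_1(T^{2t})\,\alpha_-$, and so by Lemma 4.1
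$$[\alpha_+]-[\alpha_-]=\Phi_1\beta(t).$$

The matrix $J=\operatorname{diag}(-1,1)$ is an isometry from $P(t)$ to $-P(t)$, since $\mu=-\mu$. It satisfies $J\alpha_+J=\alpha_-$. Therefore $[\alpha_-]=-[\alpha_+]$, and we may take $\phi=[\alpha_+]$. ∎

## 5. Computation of $\mathcal U_*(A\rtimes Q)$

Here we prove Theorem 1.5, together with the following supplement.

**Addendum 5.1.** *The isomorphism $\mathcal U_3(A\rtimes Q)\cong\mathbb Z_8[X]$ can be chosen so that $\phi\mapsto[1]$ and $\Phi_x\beta(t)\mapsto2[x]$ for every positive $x\in A$.*

Put $G=A\rtimes Q$. It is solvable, hence a Farrell–Jones group [We], so elements of $L_*(\mathbb ZG)$ have images in $\mathcal U_*(G)$. Note that $G_0\subseteq G$.

**Step One.** Let $D_A=A\rtimes\{\pm1\}$. It is the directed union of the groups $D_{1/n}$, for $n$ a positive integer invertible in $A$. Let $A_+$ be the multiplicative monoid of positive elements of $A$. By (3) and Proposition 2.4,
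$$\mathbb Z[A_+]\otimes_{\mathcal V}NL_n\cong\mathcal U_n(D_A),\qquad[x]\otimes y\mapsto\Phi_x(y).$$
Dilation by $q\in A_+$ fixes $a$ and carries $\tau_x$ to $\tau_{qx}$. So it acts as multiplication by $[q]$.

Since $2\in A^\times$, the operator $V_2$ has been inverted, and the summands $\mathcal V/\langle2,V_2\rangle$ disappear. Let $A_{od}\subset A_+$ consist of the elements of 2-adic valuation zero, and put
$$B=\mathbb Z[V_2,V_2^{-1}]/\langle4,2V_2-2\rangle .$$
Theorem 2.3 gives $\mathcal U_0(D_A)=\mathcal U_1(D_A)=0$, and
$$\mathcal U_2(D_A)=\mathbb Z_2[A_{od}],\qquad\mathcal U_3(D_A)=B[A_{od}].$$
Here $V_2$ acts as the identity on $\mathcal U_2(D_A)$.

**Step Two.** Write $Q=\{\pm1\}\times\langle2\rangle\times Q'$ with $Q'=Q\cap A_{od}$. The group $Q'$ is free abelian. It acts freely on $A_{od}$, with quotient $X$.

Adjoin the elements of a basis of $Q'$ to $D_A$ one at a time. At each stage the new element acts freely on the orbit set of the previous ones. So the map $1-s_*$ of Lemma 2.2 is injective, and we simply pass to coinvariants. Taking the union, we find for $N=D_A\rtimes Q'$ that $\mathcal U_0(N)=\mathcal U_1(N)=0$ and
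$$\mathcal U_2(N)=\mathbb Z_2[X],\qquad\mathcal U_3(N)=B[X].$$

**Step Three.** We have $G=N\rtimes\langle s\rangle$, with $s$ acting by $V_2$.

On $B$, the cokernel of $1-V_2$ is $\mathbb Z_4$. Its kernel is $2B\cong\mathbb Z_2$, since $1-V_2$ kills $2B$ and is injective on $B/2B=\mathbb Z_2[V_2^{\pm1}]$. Lemma 2.2 now gives
$$\mathcal U_0(G)=\mathbb Z_2[X],\qquad\mathcal U_1(G)=0,\qquad\mathcal U_2(G)=\mathbb Z_2[X],$$
and an exact sequence
$$0\to\mathbb Z_4[X]\to\mathcal U_3(G)\to\mathbb Z_2[X]\to0.\tag{4}$$
The basis element $[x]$ on the left maps to $\Phi_x\beta(t)$.

**Step Four.** We solve the extension problem. For $y\in A_+$, the endomorphism $(x,q)\mapsto(yx,q)$ of $G$ acts on (4). It is inner when $y\in Q$. So (4) is a sequence of modules over the monoid ring $\mathbb Z[X]$.

Lifting and multiplying by two defines a $\mathbb Z[X]$-linear map
$$\delta\colon\mathbb Z_2[X]\to\mathbb Z_4[X]/2=\mathbb Z_2[X].$$
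By Proposition 4.3, $\delta$ takes the image of $\phi$ to $[1]$. A surjective endomorphism of a free module of rank one over a commutative ring is an isomorphism. So the image of $\phi$ is a generator of the right-hand term of (4).

The $\mathbb Z[X]$-linear map $\mathbb Z_8[X]\to\mathcal U_3(G)$ with $[1]\mapsto\phi$ therefore induces isomorphisms on both ends of (4). This proves the formula for $\mathcal U_*(G)$, and Addendum 5.1.

**Step Five.** The homology of $E_{fin}D_x$ is generated by the $L$-groups of the two reflection subgroups. This follows from the Mayer–Vietoris sequence, because $L_*(\mathbb Z)\to L_*(\mathbb Z[\mathbb Z_2])$ is split injective. Both reflections are conjugate to $a$ in $D_{x/2}$. Hence
$$L_*(\mathbb Z\langle a\rangle)\to H_*^{D_A}(E_{fin}D_A;\mathbf L)$$
is onto. It is injective because $\langle a\rangle$ is a retract of $D_A$.

Taking homotopy orbits for the positive elements of $Q$ gives
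$$L_*(\mathbb ZQ)\cong H_*^Q(E_{fin}Q;\mathbf L)\cong H_*^G(E_{fin}G;\mathbf L).$$
The retraction $G\to Q$ splits this off from $L_*(\mathbb ZG)$. ∎

## 6. The universal invariant and the proofs of the main theorems

Fix a subgroup $Q\subseteq\mathbb Q^\times$ containing $-1$ and $2$. Let $\mathcal D_Q$ be the following category.

- An object is a pair $(D,\ell)$, where $D$ is an infinite dihedral group and $\ell\in\mathbb Q^\times/Q$.
- A morphism $(D,\ell)\to(D',\ell')$ is a conjugacy class of injections $D\to D'$ whose index $k$ satisfies $\ell=k\ell'$.

The image of such an injection has trivial centralizer, so conjugating elements are unique. Thus $(D,\ell)\mapsto D$ is a functor to $\mathbf{Gr}$.

**Lemma 6.1.** *The categories $\mathcal D(\mathbb Q\rtimes Q)$ and $\mathcal D_Q$ are equivalent over $\mathbf{Gr}$. Hence $\operatorname{colim}_{\mathcal D_Q}\mathbf U\simeq\mathbf U(\mathbb Q\rtimes Q)$.*

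*Proof.* A subgroup $D\subset\mathbb Q\rtimes Q$ of dihedral type contains two distinct involutions, and hence a nontrivial translation. Being virtually cyclic, it has linear parts $\pm1$. So it is infinite dihedral, with translation subgroup generated by some $\tau_x$. Send it to $(D,[x])$. This functor is essentially surjective.

An injection $D\to D'$ of index $k$ is determined by the images of two generating involutions. An involution is determined by its fixed point in $\mathbb Q$. Exactly one affine map carries a given pair of distinct points to another. So the injection is conjugation by a unique element of $\mathbb Q\rtimes\mathbb Q^\times$.

The linear part of that element is $\pm kx'/x$, which lies in $Q$ exactly when $[x]=k[x']$. So the functor is fully faithful. The last assertion is Lemma 2.1. ∎

Now let $G$ be any group. Suppose $V\subseteq V'$ have dihedral type. Then $K_V=V\cap K_{V'}$, since an infinite subgroup of $D_\infty$ has no nontrivial finite normal subgroup. So $\overline V$ is a subgroup of $\overline{V'}$.

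Let $\mathcal C$ be a union of connected components of $\mathcal D(G)$. By Lemma 2.1, $\mathbf U(G;\mathcal C)=\operatorname{colim}_{\mathcal C}\mathbf U$ is a direct summand of $\mathbf U(G)$.

A *scale* on $\mathcal C$ is a conjugation-invariant function $V\mapsto\ell(V)\in\mathbb Q^\times/Q$ such that
$$\ell(V)=[\overline{V'}:\overline V]\;\ell(V')\qquad\text{whenever }V\subseteq V' .$$

A scale defines a functor $\mathcal C\to\mathcal D_Q$, sending $G/V$ to $(\overline V,\ell(V))$. The quotient maps $V\to\overline V$ form a natural transformation of functors to $\mathbf{Gr}$. Apply $\mathbf U$, pass to colimits, and use Lemma 6.1. This gives a map
$$\sigma\colon\mathbf U(G;\mathcal C)\to\mathbf U(\mathbb Q\rtimes Q).$$

By construction, its restriction to $\mathbf U(V)$ is induced by a homomorphism
$$V\to\overline V\cong D_x\subset\mathbb Q\rtimes Q,\qquad[x]=\ell(V).\tag{5}$$

For $Q=\mathbb Q^\times$ the constant function is a scale on all of $\mathcal D(G)$. This gives the universal invariant of the introduction. It is natural for injective homomorphisms, and for a subgroup of $\mathbb Q\rtimes\mathbb Q^\times$ it is the map induced by inclusion.

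**Proposition 6.2.** *Let $h\in G$ be reflected. Let $\mathcal C_h$ consist of the subgroups of dihedral type that contain a conjugate of a nonzero power of $h$. Then $\pi_3\mathbf U(G;\mathcal C_h)$ has an element of order four. If $Q(h)$ has infinite index in $\mathbb Q^\times$, it contains $(\mathbb Z_4)^\infty$.*

*Proof.* Inclusions between groups of dihedral type have finite index, so $\mathcal C_h$ is a union of components. Put $Q=Q(h)$.

Suppose $V\in\mathcal C_h$ contains a conjugate $y$ of $h^m$. The image of $y$ in $\overline V$ is the $j$-th power of a generator of the translation subgroup, for some $j\neq0$. Set $\ell(V)=[m/j]$.

Let $y',m',j'$ be another choice, using the same generator. Then $y^{j'}$ and $y'^{\,j}$ have the same image in $\overline V$, so their $r$-th powers agree for some $r>0$. Thus $h^{rmj'}$ is conjugate to $h^{rm'j}$, and $[m/j]=[m'/j']$. So $\ell$ is well defined. Enlarging $V$ multiplies $j$ by $\pm[\overline{V'}:\overline V]$, so $\ell$ is a scale.

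Fix $V\in\mathcal C_h$, and choose $x$ as in (5). By Proposition 4.2, for each $k\geq1$ there is an element $y_k\in L_3^p(\mathbb ZV)$ mapping to $\Phi_x\beta(t^k)=\Phi_{kx}\beta(t)$. By Addendum 5.1,
$$\sigma(y_k)=2[kx]\in\mathbb Z_8[\mathbb Q^\times/Q].\tag{6}$$
This element has order four, which proves the first assertion.

The positive integers generate $\mathbb Q^\times/Q$. If that group is infinite, infinitely many of the classes $[kx]$ are distinct, and so $2\,\pi_3\mathbf U(G;\mathcal C_h)$ is infinite. By Section 3 the group $\pi_3\mathbf U(G;\mathcal C_h)$ has bounded exponent, so it is a direct sum of cyclic groups. Infinitely many of them must have order at least four. ∎

**Proof of Theorem 1.1.** Parts (1) and (2) were proved in Sections 3 and 2. Part (3) follows from Proposition 6.2.

The relations in (4) present $G_0$, so they define a homomorphism $G_0\to G$. Every nontrivial normal subgroup of $G_0$ contains a nonzero power of $\tau$. Since $\tau$ has infinite order in $G$, the homomorphism is injective.

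The composite
$$\mathcal U_3(G_0)\to\mathcal U_3(G)\xrightarrow{\ \sigma\ }\mathcal U_3(\mathbb Q\rtimes\mathbb Q^\times)\cong\mathbb Z_8$$
is induced by the inclusion $G_0\subset\mathbb Q\rtimes\mathbb Q^\times$. By Addendum 5.1 it takes $\phi$ to a generator. ∎

**Proof of Theorem 1.2.** The Farrell–Jones hypothesis, applied to $G$ and to the stabilizers of $T$, together with (2), gives
$$H^G(\mathrm{pt},T;\mathbf L)\simeq\operatorname*{colim}_{G/V}H^V(\mathrm{pt},T;\mathbf L),$$
with $V$ virtually cyclic.

If $V$ fixes a point, then $T$ is $V$-contractible and the term vanishes. Otherwise the elements of infinite order in $V$ act by translation along an axis. Then $T$ is a model for $E_{fin}V$, and the projections
$$T\leftarrow T\times E_{fin}G\to E_{fin}G$$
identify the term naturally with $\mathbf U(V)$.

As in Lemma 2.1, it follows that
$$\mathrm{UNil}_*(G,T)=\pi_*\mathbf U(G;\mathcal H),$$
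where $\mathcal H$ consists of the subgroups of dihedral type without a fixed point. This is a union of components of $\mathcal D(G)$. It is empty if every reflected element has a fixed point.

Suppose instead that $h$ is reflected and has no fixed point. Then $\mathcal C_h\subseteq\mathcal H$. Conjugate elements have equal translation length, so $h^m$ can be conjugate to $h^n$ only if $|m|=|n|$. Hence $Q(h)=\langle-1,2\rangle$, and Proposition 6.2 applies. ∎

**Proof of Corollary 1.3.** Put $G=\pi_1X$ and use the elements $y_k$ above. By the Rothenberg sequence, $2y_k$ comes from $L_3^h(\mathbb ZV)$. By (6), the image of $L_3^h(\mathbb ZG)$ in $\mathrm{UNil}_3(G,T)$ is therefore infinite.

Cappell [C1] decomposes $L^h_3(\mathbb ZG)$ as the sum of his group $\mathrm{UNil}^h_3$ and a Mayer–Vietoris term. The latter maps to zero in $\mathrm{UNil}_3(G,T)$. So $\mathrm{UNil}_3^h$ is infinite. Each of its elements is the splitting obstruction of a homotopy equivalence to $X$ [C2]. ∎

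**Proof of Corollary 1.4.** The first assertion is immediate from Theorem 1.1.

Let $G$ be hyperbolic or CAT(0). It has a cocompact model for $E_{fin}G$, and the $L$-groups of finite groups are finitely generated. So the source of (1) is finitely generated in each degree. If there is no reflected element, the same then holds for $L_*(\mathbb ZG)$.

If $h$ is reflected, it has positive stable translation length, so $Q(h)=\langle-1,2\rangle$. By (6), the images of the $y_k$ generate an infinite torsion subgroup of $\mathcal U_3(G)$. Thus $L_3(\mathbb ZG)$ is not finitely generated. ∎

The last paragraph also applies to the example in $SL_n(\mathbb Z)$. There, comparing eigenvalues shows that $Q(h)=\langle-1,2\rangle$.

## Appendix: On formations

A formation $(W;F,G)$ consists of a nonsingular skew-quadratic form $W$ and two Lagrangians. Its class in $L_3$ obeys the following rules [R1].

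- It is additive under orthogonal sum.
- It vanishes if $F$ and $G$ are complementary.
- $[W;F,G]+[W;G,G']=[W;F,G']$.
- $[-W;F,G]=-[W;F,G]$.

For an automorphism $\alpha$ of a nonsingular form $P$, let $[\alpha]$ be the class of the formation on $P\oplus-P$ given by the diagonal and the graph $\{(\alpha x,x)\}$. By the rules above, $[\alpha\alpha']=[\alpha]+[\alpha']$. The class is invariant under isometry, and it changes sign when $P$ is replaced by $-P$.

**Lemma A.1.** *Let $(W;F,G)$ be a formation over $\mathbb Z[t]$, and let $\ell$ be a basis element of $F$. Suppose that either $\ell\in G$, or $\lambda(\ell,g)=\pm1$ for some $g\in G$. Then $[W;F,G]$ is the class of the formation on $\ell^\perp/\ell$ given by the images of $F$ and $G\cap\ell^\perp$.*

*Proof.* Choose $\ell'\in W$ with $\lambda(\ell,\ell')=1$, taking $\ell'=\pm g$ in the second case. The plane $\Pi=\langle\ell,\ell'\rangle$ is nonsingular, and $\Pi^\perp\cong\ell^\perp/\ell$.

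We have $F=\langle\ell\rangle\oplus(F\cap\Pi^\perp)$. Likewise $G$ is the sum of $G\cap\Pi^\perp$ with $\langle\ell\rangle$ in the first case, and with $\langle\ell'\rangle$ in the second. So the formation is the orthogonal sum of the stated one and a formation on $\Pi$. The Lagrangians of the latter are equal or complementary, so its class is zero. ∎
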